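\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks,citecolor=red,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Anisotropic Spin Torsors with Trivial Rost Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a field of characteristic not two. A torsor under a split spin group has trivial Rost invariant when its quadratic form lies in $I^4(k)$. Beyond Pfister forms, the first anisotropic forms in $I^4(k)$ have dimension $24$. What are they? We prove that each is the product of a $2$-fold Pfister form and an Albert form, and that they are classified up to similarity by their invariant in $H^4(k,\bZ/2)$. This settles the first open case of a 1998 conjecture of D.~Hoffmann. Previously these forms were understood only up to field extensions of odd degree. We also show that such extensions cannot be removed in general: Totaro's question on zero-cycles has a negative answer for split spin groups.
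\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and context}
Tits reduced the classification of semisimple groups to that of the anisotropic ones, and in \cite{Tits} he determined which split simple groups have anisotropic strongly inner forms. Ofek \cite{Ofek} recast this in terms of torsors. He calls a torsor \emph{isotropic} if it reduces to a proper parabolic subgroup, and he lists the simple groups whose torsors are isotropic over all fields. Outside types $A$ and $C$ his list has one entry: the spin groups of $10$-dimensional forms in $I^3$, the cube of the fundamental ideal of the Witt ring.

This entry comes from one half of a theorem of Pfister \cite{Pfister}, which says that $10$-dimensional forms in $I^3$ are isotropic. The other half describes the anisotropic forms that come next: a $12$-dimensional form in $I^3$ is the product of a binary form and an \emph{Albert form}, that is, a $6$-dimensional form of trivial signed discriminant.

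The Tits algebras of a strongly inner form are split, and the next invariant is the Rost invariant, of degree three. So the next step in the classification is the following.

\begin{question}\label{Q1}
What are the anisotropic $\Spin_N$-torsors with trivial Rost invariant?
\end{question}

This is a question about forms in $I^4$. Hoffmann \cite{Hoffmann} proved the analogue of the first half of Pfister's theorem: forms in $I^4$ of dimension $18$, $20$ or $22$ are isotropic. Vishik \cite{Vishik} extended this to every $I^n$, and Karpenko \cite{Karpenko} found all dimensions of anisotropic forms in $I^n$. For the second half, Hoffmann conjectured in \cite{Hoffmann} a positive answer to the following question.

\begin{question}\label{Q2}
Is every anisotropic form in $I^n(k)$ of dimension $2^n+2^{n-1}$ the product of an $(n-2)$-fold Pfister form and an Albert form?
\end{question}

The case $n=2$ is a tautology and $n=3$ is Pfister's theorem. For $n\geq4$ the answer has, to our knowledge, been known only over special fields, such as iterated Laurent series fields over a linked field; see Lorenz \cite{Lorenz} and Huang, Ofek and Reichstein \cite{HOR}.

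Over general fields the closest result is due to Harvey and Karpenko \cite{HK}. Using Chow groups, they show for $n\ge3$ that such a form splits over an extension of degree not divisible by $4$. For $n=4$ they deduce a description of the forms up to extensions of odd degree. The conjecture predicts a splitting field of degree exactly two. That would follow from their theorem if the following case of a question of Totaro \cite{Totaro} had a positive answer.

\begin{question}\label{Q3}
Let $X$ be a torsor under a split semisimple group. If $X$ has a zero-cycle of degree $d$, does it have a closed point of degree dividing $d$?
\end{question}

Totaro asked this for all homogeneous varieties. Florence \cite{Florence} and Parimala \cite{Parimala} gave counterexamples that are not torsors, and Gordon-Sarney and Suresh \cite{GS} gave counterexamples among torsors under non-split groups. Ofek, Reichstein and Scavia \cite{ORS} obtained a positive result for torsors over iterated Laurent series fields over an algebraically closed field. We know of no earlier counterexample for a split group.

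\subsection{Main results}
In Section~\ref{sec:class} we answer Question~\ref{Q2} for $n=4$.

\begin{theorem}\label{main}
Let $k$ be a field of characteristic not two and let $\theta$ be an anisotropic $24$-dimensional form in $I^4(k)$. Then
\[
\theta\cong\pf{a,b}\otimes\alpha
\]
for some $a,b\in k^*$ and some Albert form $\alpha$ over $k$.
\end{theorem}

Thus $\theta$ splits over a quadratic extension, is Witt equivalent to a sum of two scaled Pfister forms, and is described by seven parameters. The next theorem completes the classification. It is the analogue of Jacobson's theorem that an Albert form is determined up to similarity by its biquaternion algebra.

\begin{theorem}\label{similar}
Two anisotropic $24$-dimensional forms in $I^4(k)$ are similar if and only if they have the same class in $I^4(k)/I^5(k)\cong H^4(k,\bZ/2)$.
\end{theorem}

Let $\Spin_N$ be the spin group of the split $N$-dimensional form of signed discriminant one. A torsor $[\gamma]\in H^1(k,\Spin_N)$ determines an $N$-dimensional form $q_\gamma$. Put $q_\gamma^+=q_\gamma$ for even $N$ and $q_\gamma^+=q_\gamma\perp\qf{-1}$ for odd $N$. We obtain the following answer to Question~\ref{Q1} for $N\le26$.

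\begin{corollary}\label{torsors}
Let $7\leq N\leq26$. A torsor $[\gamma]\in H^1(k,\Spin_N)$ has trivial Rost invariant if and only if $q_\gamma^+$ is Witt equivalent to $\pf{a,b}\otimes\alpha$ for some $a,b\in k^*$ and some Albert form $\alpha$. Such a torsor splits over an extension of degree at most two. It is isotropic unless $N\in\{15,16,17,23,24,25\}$.
\end{corollary}

We derive Theorem~\ref{main} from a result on forms whose degree three invariant is a symbol. It is proved in Section~\ref{sec:twenty}.

\begin{theorem}\label{twenty}
Let $\sigma$ be a $3$-fold Pfister form and let $\varphi$ be a form of dimension at most $20$ with $\varphi\equiv\sigma \bmod I^4(k)$. Then $\varphi$ is Witt equivalent to $c\sigma\perp\pi$, where $c\in k^*$ and $\pi$ is similar to a $4$-fold Pfister form.
\end{theorem}

The form $\varphi$ loses dimension over the function field of a suitable conic. A theorem of Rost then joins it to a smaller form by a chain of elementary modifications, none of which increases the dimension. We carry the conclusion of Theorem~\ref{twenty} back along this chain, two steps at a time. Each double step reduces to linear algebra over a quaternion algebra.

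Our method does not settle Question~\ref{Q2} for $n\geq5$, where the conic would have to be replaced by a larger Pfister quadric.

Finally, in Section~\ref{sec:totaro} we answer Question~\ref{Q3} negatively.

\begin{theorem}\label{totaro}
For every $n\geq3$ there are a field $F$ of characteristic zero and a form in $I^n(F)$ which becomes hyperbolic over extensions of degrees $8$ and $12$, but over no extension of degree dividing $4$. In particular, some torsor under a split spin group has a zero-cycle of degree $4$ and no closed point of degree dividing $4$.
\end{theorem}

\subsection{Notational conventions}
All fields have characteristic not two and all forms are regular. We write $W$ and $I^n$ for $W(k)$ and $I^n(k)$. The symbols $=$, $+$ and $-$ between forms refer to $W$, while $\cong$ denotes isometry. For $x\in W$ we write $x_\an$ for the anisotropic form in the class $x$, and we put
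\[
\|x\|=\dim x_\an .
\]
The set of non-zero values of a form $\varphi$ is $D(\varphi)$. We set $\pf{a_1,\dots,a_n}=\bigotimes_i\qf{1,-a_i}$. The set of forms similar to an $n$-fold Pfister form, possibly hyperbolic, is denoted $GP_n$. Two forms \emph{share $s$ dimensions} if they have isometric subforms of dimension $s$.

\section{The gap theorem and a theorem of Rost}

We use two substantial results. The first generalizes the isotropy of $\Spin_{10}$-torsors.

\begin{theorem}[\cite{Hoffmann,Vishik,Karpenko}]\label{gap}
If $x\in I^n$ and $\|x\|<2^{n+1}$, then $\|x\|=2^{n+1}-2^i$ for some $1\leq i\leq n+1$.
\end{theorem}

A form of dimension $2^n$ in $I^n$ belongs to $GP_n$, by the Arason--Pfister Hauptsatz. Hence
\begin{equation}\label{gap4}
x\in I^4\ \text{ and }\ \|x\|<24\quad\Longrightarrow\quad x=\pi\ \text{ for some }\pi\in GP_4 .
\end{equation}
This is Hoffmann's case of Theorem~\ref{gap}. It is the only case needed for Theorems~\ref{main} and~\ref{twenty}.

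The second result comes from Rost's proof that function fields of conics are excellent.

\begin{theorem}[{\cite[Proposition]{Rost}}]\label{rost}
Let $K$ be the function field of the conic $\qf{1,-a,-b}$ and let $\varphi$ be a form over $k$. There exist forms $\varphi_0=\varphi,\varphi_1,\dots,\varphi_p$, forms $\psi_1,\dots,\psi_p$ and scalars $c_1,\dots,c_p\in k^*$ such that
\[
\varphi_{j-1}\cong c_j\pf a\perp\psi_j,\qquad
\varphi_j\cong c_jb\pf a\perp\psi_j\qquad(1\le j\le p),
\]
and $(\varphi_p)_\an$ remains anisotropic over $K$.
\end{theorem}

\begin{corollary}\label{chain}
Let $\rho=\pf{a,b}$ and let $x\in W$ satisfy $\|x_K\|<\|x\|$. There exist $c_1,\dots,c_m\in k^*$ such that the classes $x_j=x-\rho\otimes\qf{c_1,\dots,c_j}$ satisfy
\[
\|x_j\|=\|x\|\quad(0\leq j<m),\qquad \|x_m\|<\|x\| .
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{rost} to $x_\an$. All the $\varphi_j$ have the same dimension, and $\varphi_j=\varphi_{j-1}-c_j\rho$. Since $\rho_K$ is hyperbolic, $\|\varphi_p\|=\|x_K\|<\|x\|$. Take for $m$ the first index such that $\varphi_m$ is isotropic.
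\end{proof}

\section{Preliminaries}

The following facts are standard; see \cite{Lam,EKM}. Part (2) contains a theorem of Wadsworth and Shapiro, and part (5) is the linkage theorem of Elman and Lam.

\begin{lemma}\label{facts}\leavevmode
\begin{enumerate}
\item If $\varphi$ and $\psi$ share $s$ dimensions, then $\|\varphi-\psi\|\leq\dim\varphi+\dim\psi-2s$. The converse holds if $\varphi$ and $\psi$ are anisotropic.
\item Let $\rho$ be an anisotropic Pfister form of dimension at least two. Then $(\rho\otimes\gamma)_\an\cong\rho\otimes\gamma'$ for some $\gamma'$ with $\dim\gamma'\equiv\dim\gamma \bmod 2$. If $\rho\otimes\gamma$ is anisotropic and represents $c$, then $\rho\otimes\gamma\cong c\rho\perp(\rho\otimes\gamma'')$ for some $\gamma''$. An anisotropic form that is hyperbolic over $k(\rho)$ is divisible by $\rho$.
\item If an anisotropic form has Witt index at least $s$ over $k(\sqrt a)$, then it has a subform $\pf a\otimes\gamma$ with $\dim\gamma=s$.
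\item Two forms in $GP_n$ that are congruent modulo $I^{n+1}$ are similar.
\item Let $\pi,\sigma$ be anisotropic Pfister forms and let $c,d\in k^*$. The Witt index of $c\pi\perp d\sigma$ is zero or a power of two. If it is $2^r$, then $\pi\cong\rho\otimes\pi_1$ and $\sigma\cong\rho\otimes\sigma_1$ for Pfister forms $\rho,\pi_1,\sigma_1$ with $\rho$ an $r$-fold Pfister form.
\end{enumerate}
\end{lemma}

The next lemma is where quaternion algebras enter.

\begin{lemma}\label{linear}
Let $\rho=\pf{a,b}$, and let $\gamma$ be a $4$-dimensional form such that $\rho\otimes\gamma$ is anisotropic. Let $\mu$ be a $10$-dimensional subform of $\rho\otimes\gamma$. Then at least one of the following holds:
\begin{enumerate}
\item $\mu$ shares $3$ dimensions with $c\rho$ for some $c\in k^*$;
\item $\mu$ shares $5$ dimensions with $\rho\otimes\qf{c,d}$ for some $c,d\in k^*$.
\end{enumerate}
\end{lemma}

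\begin{proof}
Let $Q=(a,b)$, with standard generators $i,j$. It is a division algebra with norm form $\rho$. Regard $\gamma$ as a diagonal hermitian form $h$ on the right $Q$-space $V=Q^4$. Then $\rho\otimes\gamma$ is the quadratic form $v\mapsto h(v,v)$. Every $Q$-subspace of $V$ has an $h$-orthogonal basis. So the restriction of the quadratic form to a $Q$-subspace of rank $r$ is the product of $\rho$ and an $r$-dimensional form.

Let $M\subset V$ be the $k$-subspace carrying $\mu$. It has codimension $6$. Put $K_1=k+ki$, $K_2=k+kj$ and
\[
N=(K_1\times K_2)\oplus k\cdot(j,i)\ \subset\ Q^2 .
\]
Then $\dim_kN=5$. We claim that $\dim_k(N\cap L)\leq2$ for every $Q$-line $L\subset Q^2$. For the two coordinate lines the intersections are $K_1\times0$ and $0\times K_2$. Any other line is $L=\{(z,\lambda z):z\in Q\}$ with $\lambda\neq0$. If $\dim_k(N\cap L)\geq3$, then $L$ meets $K_1\times K_2$ in dimension at least two, so $\lambda K_1=K_2$. As $1\in K_2$, this forces $\lambda\in K_1$ and hence $K_1=K_2$, which is false. The claim follows.

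The space $\Hom_Q(Q^2,V)$ has dimension $32$ over $k$. The requirement $f(N)\subset M$ imposes $5\cdot6=30$ linear conditions on $f$. Hence some $f\neq0$ satisfies it.

If $f$ is injective, then $f(N)$ is a $5$-dimensional subspace of both $M$ and the $Q$-plane $f(Q^2)$. This gives (2). Otherwise $\ker f$ and $f(Q^2)$ are $Q$-lines, and $\dim_kf(N)\geq3$ by the claim. This gives (1).
\end{proof}

\section{Forms congruent to a $3$-fold Pfister form}\label{sec:twenty}

In this section we prove Theorem~\ref{twenty}. Fix an anisotropic Pfister form $\rho=\pf{a,b}$ and consider the ideal
\[
J=\rho I+I^4\subset W .
\]
For $e\in k^*$ put $\sigma_e=\rho\otimes\pf e$. An even-dimensional form is congruent modulo $I^2$ to some $\pf e$. So each $x\in J$ is congruent modulo $I^4$ to some $\sigma_e$, and then also to $c\sigma_e$ for every $c\in k^*$.

Call $x\in J$ \emph{decomposable} if
\[
x=\pi+\rho\otimes\qf{c,d}\qquad\text{for some }\pi\in GP_4\text{ and }c,d\in k^* .
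\]
Either summand may be hyperbolic. By \eqref{gap4} we have the following criterion.
\begin{equation}\label{crit}
\text{If }x\equiv\sigma_e \bmod I^4\text{ and }\|x-c\sigma_e\|\leq22\text{ for some }c\in k^*,\text{ then }x\text{ is decomposable.}
\end{equation}
Our goal is to show that every $x\in J$ with $\|x\|\leq20$ is decomposable. Note that $\|x\|$ is even.

\begin{lemma}\label{eighteen}
If $x\in J$ and $\|x\|\leq18$, then $x$ is decomposable and $\|x\|\leq16$.
\end{lemma}

\begin{proof}
We may assume $x\neq0$. Let $x\equiv\sigma_e \bmod I^4$. If $\|x\|\leq16$, choose $c\in D(x_\an)$. Then $\|x-c\sigma_e\|\leq16+8-2=22$, and \eqref{crit} applies.

It remains to exclude $\|x\|=18$. Over $k(\sqrt a)$ the class $x$ lies in $I^4$, so $x_\an$ becomes isotropic by \eqref{gap4}. By Lemma~\ref{facts}(3) it has a subform $c\pf a$, which is also a subform of $c\sigma_e$. Hence $\|x-c\sigma_e\|\leq18+8-4=22$, and $x=\pi+c\sigma_e$ with $\pi\in GP_4$. Since $\|x\|=18$, both summands are anisotropic and $\pi\perp c\sigma_e$ has Witt index $3$. This contradicts Lemma~\ref{facts}(5).
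\end{proof}

\begin{lemma}\label{five}
Let $x\in J$ with $\|x\|=20$. Suppose that $x_\an$ shares $3$ dimensions with a form $c\rho$, or $5$ dimensions with a form $\rho\otimes\qf{c,d}$. Then $x$ is decomposable.
\end{lemma}

\begin{proof}
In the first case let $x\equiv\sigma_e \bmod I^4$. Since $c\rho$ is a subform of $c\sigma_e$, we get $\|x-c\sigma_e\|\leq20+8-6=22$, and \eqref{crit} applies.

In the second case put $\tau=\rho\otimes\qf{c,d}$ and $y=x-\tau\in J$. Then $\|y\|\leq20+8-10=18$. So $\tau$ is anisotropic, and Lemma~\ref{eighteen} gives $\|y\|\leq16$.

Choose $t\in k^*$ with $-t\in D(\tau)$. If $\|y\|=16$, we require in addition that $t\in D(y_\an)$. This is possible because $\|y+\tau\|=20<24$, so that $y_\an\perp\tau$ is isotropic.

Let $y\equiv\sigma_e \bmod I^4$. Whether $\|y\|=16$ or $\|y\|\leq14$, our choice of $t$ gives $\|y-t\sigma_e\|\leq22$. Thus $y=\pi+t\sigma_e$ with $\pi\in GP_4$. Since $\tau$ represents $-t$, we have $\tau\cong-t\sigma_f$ with $f=-cd$. Therefore
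\[
x=\pi+t\sigma_e-t\sigma_f=\pi+\rho\otimes\qf{tf,-te}.\qedhere
\]
\end{proof}

We can now show that decomposability survives two steps of Rost's chain.

\begin{lemma}\label{double}
Let $x\in J$ with $\|x\|\leq20$. If $x-\rho\otimes\qf{c,d}$ is decomposable for some $c,d\in k^*$, then so is $x$.
\end{lemma}

\begin{proof}
By Lemma~\ref{eighteen} we may assume $\|x\|=20$. By hypothesis $x=\pi+\rho\otimes\gamma$ with $\pi\in GP_4$ and $\dim\gamma=4$. If $\rho\otimes\gamma$ is isotropic, then $x$ is decomposable by Lemma~\ref{facts}(2).

Suppose it is anisotropic. We have
\[
\|x-\rho\otimes\gamma\|\leq16=20+16-2\cdot10 .
\]
By Lemma~\ref{facts}(1), the forms $x_\an$ and $\rho\otimes\gamma$ have a common subform $\mu$ of dimension $10$. Applying Lemma~\ref{linear} to $\mu$ shows that $x$ satisfies the hypothesis of Lemma~\ref{five}.
\end{proof}

\begin{proposition}\label{all}
Every $x\in J$ with $\|x\|\leq20$ is decomposable.
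\end{proposition}

\begin{proof}
By Lemma~\ref{eighteen} we may assume $\|x\|=20$. Let $K$ be the function field of the conic $\qf{1,-a,-b}$. Then $x_K\in I^4(K)$, so $\|x_K\|\leq16$ by \eqref{gap4}. Let $x=x_0,x_1,\dots,x_m$ be the classes given by Corollary~\ref{chain}. Note that $x_j\in J$ for even $j$.

The last class of even index is decomposable. If $m$ is even, this is Lemma~\ref{eighteen}. If $m$ is odd, then modulo $I^4$ the class $x_m$ is the product of $\rho$ and an odd-dimensional form. An odd-dimensional form is congruent modulo $I^2$ to a form $\qf c$, so $x_m-c\rho\in I^4$ for some $c\in k^*$. As $\|x_m-c\rho\|\leq18+4$, we get $x_m=\pi+c\rho$ with $\pi\in GP_4$. Thus $x_{m-1}=\pi+\rho\otimes\qf{c,c_m}$ is decomposable.

For even $j\le m-2$ we have $x_j-\rho\otimes\qf{c_{j+1},c_{j+2}}=x_{j+2}$. By Lemma~\ref{double} and descending induction, all classes $x_j$ of even index are decomposable. In particular $x_0$ is.
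\end{proof}

\begin{proof}[Proof of Theorem~\ref{twenty}]
If $\sigma$ is hyperbolic, the assertion follows from \eqref{gap4}. Otherwise write $\sigma=\rho\otimes\pf e$ with $\rho$ an anisotropic $2$-fold Pfister form. By Proposition~\ref{all}, $\varphi=\pi+\tau$ with $\pi\in GP_4$ and $\tau\in GP_3$. Since $\tau\equiv\sigma \bmod I^4$, Lemma~\ref{facts}(4) shows that $\tau$ is similar to $\sigma$.
\end{proof}

\section{Classification of $24$-dimensional forms in $I^4$}\label{sec:class}

\subsection{Structure}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose a binary subform $t\pf u$ of $\theta$. Then $\theta$ is isotropic over the quadratic extension $k(\sqrt u)$. By \eqref{gap4} its Witt index there is at least $4$. By Lemma~\ref{facts}(3), $\theta$ has a subform $\pf u\otimes\qf{t_1,t_2,t_3}$. This is also a subform of $t_1\sigma$, where
\[
\sigma=\pf{u,-t_1t_2,-t_1t_3}.
\]
Hence $\|\theta-t_1\sigma\|\leq24+8-12=20$. Moreover $\theta-t_1\sigma\equiv\sigma \bmod I^4$. By Theorem~\ref{twenty} there are $\pi\in GP_4$ and $c\in k^*$ such that
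\[
\theta=\pi+\sigma\otimes\qf{t_1,c}.
\]

Thus $\theta$ is Witt equivalent to a sum of two forms in $GP_4$. Since $\|\theta\|=24$, both are anisotropic and their orthogonal sum has Witt index $4$. In particular, for some $z\in k^*$ the first represents $z$ and the second represents $-z$. So $\theta=z(\pi_1-\pi_2)$ for $4$-fold Pfister forms $\pi_1,\pi_2$. By Lemma~\ref{facts}(5) we can write $\pi_i\cong\pf{a,b,c_i,d_i}$ for $i=1,2$. Then
\[
\theta=\pf{a,b}\otimes z\qf{-c_1,-d_1,c_1d_1,c_2,d_2,-c_2d_2}.
\]
The second factor is an Albert form. Both sides have dimension $24$, so they are isometric.
\end{proof}

\subsection{Similarity}
Once the Pfister factor is available, uniqueness follows from the usual arguments with Pfister multiples; compare \cite{Hoffmann,Lorenz}.

\begin{proof}[Proof of Theorem~\ref{similar}]
Similar forms in $I^4$ are congruent modulo $I^5$. Conversely, let $\theta_1\equiv\theta_2 \bmod I^5$ be anisotropic $24$-dimensional forms in $I^4$. After scaling, both represent $1$.

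By Theorem~\ref{main}, $\theta_1$ is divisible by an anisotropic $2$-fold Pfister form $\rho$. Over $k(\rho)$ the form $\theta_2$ lies in $I^5$ and has dimension less than $32$, so it is hyperbolic. By Lemma~\ref{facts}(2) we can write $\theta_i\cong\rho\perp\psi_i$ with $\psi_i$ divisible by $\rho$, for $i=1,2$.

We have $\psi_1-\psi_2\in I^5$ and $\|\psi_1-\psi_2\|\leq40$. Theorem~\ref{gap} gives $\|\psi_1-\psi_2\|\leq32$, so $\psi_1$ and $\psi_2$ have a common value $u$. Therefore
\[
\theta_i\cong(\rho\otimes\qf{1,u})\perp\chi_i\qquad\text{with $\chi_i$ divisible by $\rho$.}
\]
Choose $v\in D(\chi_1)$ and put $\pi=\rho\otimes\pf{-u,-v}$. The forms $\theta_1$ and $\pi$ share the subform $\rho\otimes\qf{1,u,v}$, so $\|\theta_1-\pi\|\leq16$. Hence $\theta_1=\pi+y_1\tau$ for a $4$-fold Pfister form $\tau$ and some $y_1\in k^*$. Both $\pi$ and $\tau$ are anisotropic, because $\|\theta_1\|=24$.

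The forms $\theta_2$ and $\pi$ share $8$ dimensions, so $\|\theta_2-\pi\|\leq24$. The class $\theta_2-\pi$ is congruent to $\tau$ modulo $I^5$. It is therefore non-zero, and it vanishes over $k(\tau)$. So its anisotropic part is divisible by $\tau$, and for dimension reasons $\theta_2=\pi+y_2\tau$ with $y_2\in k^*$.

Finally, each form $\pi\perp y_i\tau$ is isotropic. Choose $z_i\in D(\pi)$ with $-z_i\in D(y_i\tau)$. Then $\theta_i=z_i(\pi-\tau)$ for $i=1,2$, so $\theta_1$ and $\theta_2$ are similar.
\end{proof}

\subsection{Torsors}
We recall three facts about a torsor $[\gamma]\in H^1(k,\Spin_N)$ with $N\ge7$.
\begin{itemize}
\item Its Rost invariant is the Arason invariant of $q_\gamma^+\in I^3$; see \cite[\S31.B]{KMRT}. By the theorem of Merkurjev--Suslin and Rost, this vanishes if and only if $q_\gamma^+\in I^4$.
\item It is isotropic if and only if $q_\gamma$ is isotropic; see \cite[\S5.3]{Ofek}.
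\item It is trivial if and only if $q_\gamma$ is split. Indeed, the spinor norm of an isotropic form is surjective, so $H^1(k,\Spin_N)\to H^1(k,\SO_N)$ has trivial kernel.
\end{itemize}

\begin{proof}[Proof of Corollary~\ref{torsors}]
Every form $\pf{a,b}\otimes\alpha$ lies in $I^4$. Conversely, suppose $q_\gamma^+\in I^4$. Since $\dim q_\gamma^+\leq26$, Theorem~\ref{gap} gives $\|q_\gamma^+\|\in\{0,16,24\}$. In the first two cases $q_\gamma^+$ is Witt equivalent to a form in $GP_4$, hence to some $\pf{a,b}\otimes\alpha$ with $\alpha$ an isotropic Albert form. In the third case Theorem~\ref{main} applies.

In all cases $q_\gamma$ splits over $k(\sqrt a)$, and so does $[\gamma]$. If $q_\gamma$ is anisotropic, then $N$ differs from $\|q_\gamma^+\|$ by at most one. This gives the list of values of $N$.
\end{proof}

\section{Splitting fields of larger spin torsors}\label{sec:totaro}

The torsors in Corollary~\ref{torsors} have closed points of the smallest degree that zero-cycles allow. We now show that this fails for large $N$. As in Florence's examples \cite{Florence}, the source of the failure is a quadratic condition on square classes of a $p$-adic field.

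Put $k=\bQ_2$ and $F_0=k((s))((t))$. The group $k^*/k^{*2}$ has basis $B=\{-1,2,5\}$. Consider the following seven forms in $I^2(F_0)$:
\begin{equation}\label{seven}
\pf{a,s},\quad\pf{a,t}\quad(a\in B),\qquad \alpha=\qf{-s,-t,st,-1,-1,-1}.
\end{equation}
In the Witt ring, $\alpha=\pf{s,t}-\pf{-1,-1}$. Let $\varphi_1,\dots,\varphi_{49}$ be a list in which each of these forms occurs seven times.

Fix $n\geq3$. Let $F$ be the iterated Laurent series field over $F_0$ in variables $y_{j,i}$, where $1\leq j\leq49$ and $0\leq i\leq n-2$. Let $M_j$ be the set of monomials $y_{j,0}\prod_{i\in S}y_{j,i}$ with $S\subset\{1,\dots,n-2\}$. Define
\[
q=\mathop{\perp}_{j=1}^{49}\ \mathop{\perp}_{m\in M_j}m\varphi_j .
\]
The $j$-th block is $y_{j,0}\pf{-y_{j,1},\dots,-y_{j,n-2}}\otimes\varphi_j$, so $q\in I^n(F)$.

\begin{lemma}\label{splits}
The form $q$ is hyperbolic over extensions of $F$ of degrees $8$ and $12$.
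\end{lemma}

\begin{proof}
It suffices to split the forms \eqref{seven}. The field $F(\sqrt{-1},\sqrt s,\sqrt t)$ does so, and it has degree $8$.

Let $\ell/k$ be a cubic extension. Then $\ell^*/\ell^{*2}$ has dimension $5$ over $\bZ/2$, and the Hilbert symbol is a non-degenerate pairing on it. Since $[\ell:k]$ is odd, $k^*/k^{*2}$ embeds as a non-degenerate subspace of dimension $3$. Its orthogonal complement is non-zero and non-degenerate. So there are $u,u'\in\ell^*$ such that $(a,u)_\ell$ and $(a,u')_\ell$ are split for all $a\in B$, while $(u,u')_\ell$ is not. There is only one quaternion division algebra over $\ell$, so $(u,u')_\ell\cong(-1,-1)_\ell$.

The field $(F\otimes_k\ell)(\sqrt{us},\sqrt{u't})$ has degree $12$ over $F$. Over it we have $\pf{a,s}=\pf{a,u}=0$ and $\pf{a,t}=\pf{a,u'}=0$ for $a\in B$, and $\alpha=\pf{u,u'}-\pf{-1,-1}=0$.
\end{proof}

\begin{lemma}\label{nosplit}
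The form $q$ is not hyperbolic over any extension $E/F$ of degree dividing $4$.
\end{lemma}

\begin{proof}
Suppose $q_E$ is hyperbolic. The Laurent series valuation $v$ on $F$ is henselian with residue field $k$, and it extends uniquely to $E$. Let $\Gamma_F\subset\Gamma_E$ be the value groups and let $\ell$ be the residue field of $E$. Then $[\Gamma_E:\Gamma_F]\,[\ell:k]=[E:F]$. The kernel $A$ of $\Gamma_F/2\Gamma_F\to\Gamma_E/2\Gamma_E$ is isomorphic to the $2$-torsion subgroup of $\Gamma_E/\Gamma_F$. So $|A|\leq4$.

We use Springer's theorem for henselian fields in the following form. Group the entries of a diagonal form over $E$ by their values in $\Gamma_E/2\Gamma_E$. The form is hyperbolic if and only if each group is. A form with unit entries is hyperbolic if and only if its residue form is.

We first show that all seven forms \eqref{seven} are hyperbolic over $E$. Let $\overline A$ be the image of $A$ in the quotient of $\Gamma_F/2\Gamma_F$ by $v(s)$ and $v(t)$. Let $m\in M_j$ and $m'\in M_{j'}$ be distinct monomials. If an entry of $m\varphi_j$ and an entry of $m'\varphi_{j'}$ fall in the same group, then $v(mm')$ gives a non-zero element of $\overline A$. This element determines the set $\{j,j'\}$, as one sees from the variables that occur in $mm'$ to an odd power. Since $\overline A$ has at most three non-zero elements, at most six indices $j$ arise in this way. For every other $j$ and every $m\in M_j$, the entries of $m\varphi_j$ form a union of groups, so $(\varphi_j)_E$ is hyperbolic. Each form in \eqref{seven} occurs seven times, so all of them are hyperbolic over $E$.

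Suppose $v(s)\notin2\Gamma_E$. Applying Springer's theorem to the forms $\pf{a,s}$, we find that every $a\in B$ is a square in $\ell$. Then $[\ell:k]\geq8$, which is impossible. The same argument applies to $t$. Hence $v(s),v(t)\in A$. It follows that $[\Gamma_E:\Gamma_F]=4$ and $\ell=k$.

By Hensel's lemma, $s\in uE^{*2}$ for some $u\in k^*$. For $a\in B$ the form $\pf{a,u}$ is hyperbolic over $E$, hence over $k$. As the Hilbert symbol is non-degenerate, $u$ is a square. So $s$ is a square in $E$, and $\alpha_E=-\pf{-1,-1}$. This class is non-zero because $\pf{-1,-1}$ is anisotropic over $\bQ_2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{totaro}]
The first assertion follows from Lemmas~\ref{splits} and~\ref{nosplit}. Since $q\in I^3(F)$, it is the form attached to a $\Spin_N$-torsor $X$ over $F$, where $N=\dim q$. This torsor has a point over an extension $E$ if and only if $q_E$ is hyperbolic. So $X$ has zero-cycles of degrees $8$ and $12$, hence one of degree $4$, and it has no closed point of degree dividing $4$.
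\end{proof}

\end{document}
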